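\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,esint,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\osc}{osc}

\title[Lebesgue points and continuity for $2\times2$ systems]{Lebesgue points and continuity for entropy solutions of $2\times2$ hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every point outside the jump set of a bounded entropy solution of a genuinely nonlinear $2\times2$ system is a Lebesgue point, which answers a question of Ancona, Marconi and Talamini. For systems satisfying the interaction condition of Glimm and Lax we also prove that $L^1$ closeness to a constant implies $L^\infty$ closeness. Their solutions are therefore continuous outside the jump set and have the Strong Trace Property of the $L^2$ stability theory. The main tool is a quantitative Liouville-type theorem in a backward characteristic cone.
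\end{abstract}

\maketitle

\section{Introduction}

This paper is about the pointwise behaviour of bounded entropy solutions of a system of two conservation laws,
\begin{equation}\label{eq:sys}
\partial_tu+\partial_xf(u)=0,\qquad u:\Omega\subset\R^2\to\mathcal U\subset\R^2 .
\end{equation}

For large bounded data such solutions come from compensated compactness, which gives no bound on the total variation. They are nevertheless expected to resemble $BV$ functions. Ancona, Marconi and Talamini \cite[Section 1.1]{AMT25} attach to a solution a jump set $\mathbf J$, of dimension at most one, and list among the expected properties:
\begin{itemize}
\item[(L)] every point outside $\mathbf J$ is a Lebesgue point of $u$;
\item[(C)] every point outside $\mathbf J$ is a point of continuity of $u$.
\end{itemize}
They prove that these points have vanishing mean oscillation. This still allows the averages of $u$ on shrinking balls to drift forever, so it gives neither property.

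For scalar laws (C) is known under nondegeneracy assumptions \cite{BM17,Sil19}, following the structure theorem of \cite{DOW03}. The sign of the entropy production matters there: without it, the result of \cite{LO18} for Burgers' equation bounds only the dimension of the set of non-Lebesgue points. For isentropic gas dynamics with $\gamma=3$, Golding \cite{Gol23} proved semicontinuity of the Riemann invariants, and \cite{AMT26} proved that the dissipation is rectifiable. For general systems Talamini \cite{Tal26} recently obtained traces on Lipschitz curves in an integral sense. The $L^2$ stability theory \cite{LV11,CKV22} assumes more, namely traces attained uniformly at almost every time. Whether bounded entropy solutions have this \emph{Strong Trace Property} is recorded as open in \cite{Kru26,KMOV26}. It can fail if genuine nonlinearity is dropped and only one entropy inequality is imposed \cite{Kru26}.

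We prove (L) for all genuinely nonlinear systems with a uniformly convex entropy. We prove (C) and the Strong Trace Property for those which satisfy the structural condition of Glimm and Lax \cite{GL70}. No smallness of the solution is assumed.

The starting point is the idea behind the half-space Liouville theorem of \cite{Tal26}, which builds on \cite{AMT25,PT00}. Entropies supported above or below a level of a Riemann invariant are positive near that level, and genuine nonlinearity orders their speeds. This forces rigidity even in a domain with boundary, provided one knows what enters through the boundary. In \cite{Tal26} the argument is applied to a blow-up limit, which is isentropic. A slow drift is invisible in every blow-up, so we need a version with errors that can be summed over all scales.

We find such a version in the backward cone bounded by the two characteristic lines through the point. Shocks that run into the point stay outside this cone. Waves that do enter it are compressive, up to errors which are superlinear in the oscillation. Hence the averages of the Riemann invariants in the cone are almost monotone in the scale, and their increments in turn control the oscillation. Together these two facts show that the averages have finite total variation.

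\subsection{General setting}
We work in the setting of \cite{AMT25,Tal26}. The flux is smooth, and $Df$ has eigenvalues $\lambda_1<\lambda_2$ with eigenvectors $r_1,r_2$. The Riemann invariants $w=(w_1,w_2)$, with $\nabla w_i\cdot r_j=\delta_{ij}$, map $\mathcal U$ diffeomorphically onto a compact rectangle. We identify a state with its Riemann coordinates. Both fields are genuinely nonlinear, and we orient the invariants so that
\begin{equation}\label{eq:gnl}
\partial_{w_1}\lambda_1<0<\partial_{w_2}\lambda_2\qquad\text{in }\mathcal U .
\end{equation}
With this choice the reflection $x\mapsto-x$ simply exchanges the two families. We assume that there is a smooth entropy pair $(\mathcal E,\mathcal Q)$ with $D^2\mathcal E>0$ in $\mathcal U$. These hypotheses are in force throughout.

\begin{defi}
A weak solution $u:\Omega\to\mathcal U$ of \eqref{eq:sys} in an open set $\Omega$ is an \emph{entropy solution} if $\partial_t\eta(u)+\partial_xq(u)\le0$ for all smooth entropy pairs with $D^2\eta\ge0$ in $\mathcal U$. Its \emph{dissipation measure} and its \emph{jump set} are
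\[
\mu=-\partial_t\mathcal E(u)-\partial_x\mathcal Q(u),\qquad
\mathbf J=\Big\{P\in\Omega:\ \limsup_{r\to0}\frac{\mu(B_r(P))}{r}>0\Big\}.
\]
\end{defi}

The production of every $C^2$ entropy is bounded by a multiple of $\mu$, so $\mathbf J$ is the set defined in \cite{AMT25}. It has $\sigma$-finite length.

\begin{thm}\label{thm:leb}
Let $u$ be an entropy solution in $\Omega$. Then every point of $\Omega\setminus\mathbf J$ is a Lebesgue point of $u$.
\end{thm}

The \emph{Glimm--Lax condition} is
\begin{equation}\label{eq:GL}
D^2w_1(r_2,r_2)>0,\qquad D^2w_2(r_1,r_1)>0\qquad\text{in }\mathcal U,
\end{equation}
where the Hessians are taken with respect to $u$. It expresses that two merging weak shocks of one family emit a rarefaction of the other. It holds for the $p$-system with $p'<0<p''$, and for isentropic gas dynamics with any $\gamma\ge1$ away from vacuum.

\begin{thm}\label{thm:eps}
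Assume \eqref{eq:GL}. For every $\varepsilon>0$ there is $\delta>0$ such that, for every entropy solution $u$ in a ball $B_r$ and every $V\in\mathcal U$,
\[
\fint_{B_r}|u-V|\le\delta\qquad\Longrightarrow\qquad \|u-V\|_{L^\infty(B_{r/2})}\le\varepsilon .
\]
\end{thm}

\begin{coro}\label{cor:main}
Assume \eqref{eq:GL} and let $u$ be an entropy solution in $\Omega$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $P\in\Omega\setminus\mathbf J$ there is a state $u(P)$ with $\|u-u(P)\|_{L^\infty(B_r(P))}\to0$ as $r\to0$.
\item If $\Omega=(0,\infty)\times\R$, then $u$ has the Strong Trace Property: for every Lipschitz curve $\gamma:[0,T]\to\R$ there are $u^\pm:[0,T]\to\mathcal U$ with
\[
\lim_{\delta\to0^+}\int_0^T\esssup_{0<y<\delta}\big|u(t,\gamma(t)\pm y)-u^\pm(t)\big|\dif t=0 .
\]
\end{enumerate}
\end{coro}

In (b) the supremum is inside the integral, whereas in \cite{Tal26} it is outside. We do not know whether Theorem \ref{thm:eps} and Corollary \ref{cor:main} hold without \eqref{eq:GL}. The condition is needed only for the upper bound in Lemma \ref{lem:DG}.

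\subsection{Structure of the paper}
Section \ref{sec:ent} collects the entropies that we use and a local integrability estimate.

Section \ref{sec:cone} studies solutions which are close to a constant in a backward cone. We prove a one-sided estimate of Oleinik type, and deduce that the dissipation is much smaller than the energy.

Section \ref{sec:liou} contains the Liouville-type theorem, which is the main step.

In Section \ref{sec:sum} we sum over scales and prove Theorem \ref{thm:leb}.

Section \ref{sec:cont} derives Theorem \ref{thm:eps} and Corollary \ref{cor:main}.

\section{Preliminaries and one-sided entropies}\label{sec:ent}

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Unless stated otherwise, constants depend only on the system. We put $y_\pm=\max(\pm y,0)$. Statements are given for the second family, and those for the first follow by reflection.

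\begin{lemma}\label{lem:ent}
There is $\bar r>0$ and, for each $k$ in the range of $w_2$, there are Lipschitz entropy pairs $(\eta_k^\pm,q_k^\pm)$, vanishing where $(w_2-k)_\pm=0$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\eta_k^\pm\approx(w_2-k)_\pm$.
\item $-C(w_2-k)_\pm^3\le\pm\big(q_k^\pm-\lambda_2(w_1,k)\eta_k^\pm\big)\le C(w_2-k)_\pm^2$.
\item If $0<\pm(k'-k)<\pm(w_2-k)\le\bar r$, then
\[
\pm\big(\eta_k^\pm q_{k'}^\pm-\eta_{k'}^\pm q_k^\pm\big)\gtrsim|k'-k|\,|w_2-k|\,|w_2-k'| .
\]
\item Every entropy solution satisfies $\partial_t\eta_k^\pm(u)+\partial_xq_k^\pm(u)\le C\mu$.
\item Under \eqref{eq:GL}, every entropy solution satisfies $\partial_t\eta_k^+(u)+\partial_xq_k^+(u)\le0$.
\end{enumerate}
\end{lemma}

We set $\eta_k^+=q_k^+=0$ for $k$ above the range of $w_2$, and $\eta_k^-=q_k^-=0$ for $k$ below it.

\begin{proof}
By \cite{PT00}, see \cite[Section 2]{Tal26}, there are entropy pairs $(\Theta[\xi],\Xi[\xi])$, smooth jointly in $\xi$ and $w$, such that $\Theta[\xi]>0$ and $\Xi[\xi]=\lambda_2\Theta[\xi]$ on $\{w_2=\xi\}$. Since $\partial_{w_2}\Xi=\lambda_2\partial_{w_2}\Theta$,
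\begin{equation}\label{eq:Xi}
\Xi[\xi]=\lambda_2(w_1,\xi)\Theta[\xi]+O(|w_2-\xi|^2).
\end{equation}
By \eqref{eq:gnl} and compactness there is $\bar r>0$ such that
\begin{equation}\label{eq:local}
\Theta[\xi]\gtrsim1,\qquad\partial_\xi\big(\Xi[\xi]/\Theta[\xi]\big)\gtrsim1\qquad\text{for }|w_2-\xi|\le\bar r ;
\end{equation}
this is \cite[Proposition 2.5]{Tal26}. For a large fixed $n$ define, where $\pm(w_2-k)>0$,
\[
(\eta_k^\pm,q_k^\pm)=\pm\int_k^{w_2}e^{\pm n\xi}\,(\Theta[\xi],\Xi[\xi])\dif\xi .
\]
These are entropy pairs because $\Xi[\xi]=\lambda_2\Theta[\xi]$ at $\xi=w_2$. For large $n$ the part $|w_2-\xi|\le\bar r$ of the integral dominates the rest, which gives (a). Property (b) follows from \eqref{eq:Xi} and \eqref{eq:local} if $|w_2-k|\le\bar r$, and is trivial otherwise. For the sign $+$, the expression in (c) equals
\[
\int_k^{k'}\!\!\int_{k'}^{w_2}e^{n(\xi+\xi')}\big(\Theta[\xi]\Xi[\xi']-\Theta[\xi']\Xi[\xi]\big)\dif\xi'\dif\xi ,
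\]
and the integrand is $\gtrsim\xi'-\xi$ by \eqref{eq:local}. The other sign is analogous.

Finally, $\eta_k^+$ is a uniform limit of smooth entropies $\eta=\int^{w_2}\varrho(\xi)\Theta[\xi]\dif\xi$, with $\varrho\ge0$ uniformly bounded and $\varrho'\ge n\varrho$. With $\varrho$ and $\Theta$ evaluated at $\xi=w_2$, and with constants independent of $n$,
\[
D^2\eta(r_2,r_2)=\varrho'\Theta+O(\varrho),\qquad
D^2\eta(r_1,r_1)=\varrho\,\Theta\,D^2w_2(r_1,r_1)+O(\varrho/n).
\]
Also $D^2\eta(r_1,r_2)=0$, as for every entropy. Hence $\eta+C\mathcal E$ has nonnegative Hessian, and the same computation applies to $\eta_k^-$. This proves (d). Under \eqref{eq:GL} we have $D^2\eta\ge0$ for large $n$, as for the entropies of Lax \cite{Lax71}. This proves (e).
\end{proof}

We shall use the interaction identity, see \cite{GP13}. Let $a_i\ge0$ and $b_i$ be bounded, with bounded support in $x$, and let $s_i=\partial_ta_i+\partial_xb_i$ be measures. For smooth functions,
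\begin{equation}\label{eq:inter}
\frac{\mathrm d}{\mathrm dt}\iint_{x<x'}a_1(x)a_2(x')=\int(a_1b_2-a_2b_1)+\int s_1\int_x^\infty a_2+\int s_2\int_{-\infty}^xa_1 .
\end{equation}
In general we apply \eqref{eq:inter} to mollifications. If the supports are compact in $\R^2$, then $s_i$ has total mass zero and $\int a_i\dif x\le\|(s_i)_+\|$. Therefore
\begin{equation}\label{eq:det}
\Big|\iint(a_1b_2-a_2b_1)\Big|\le4\,\|(s_1)_+\|\,\|(s_2)_+\| .
\end{equation}

\begin{lemma}\label{lem:loc}
Let $u$ be an entropy solution in $B_r$, let $V\in\mathcal U$, and put $D=|w(u)-V|$ and $E=\fint_{B_r}D^2$. Then, with $B'=B_{3r/4}$ and any $k>0$,
\[
\mu(B')\lesssim rE,\qquad|\{D>k\}\cap B'|\lesssim r^2E^2k^{-5},\qquad\fint_{B'}D^3\lesssim E^{4/3}.
\]
\end{lemma}

\begin{proof}
Take $r=1$. The entropy $\mathcal E$ relative to $V$ and its flux are $O(D^2)$, which gives the first bound, on any fixed smaller ball.

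Let $y=w_2-V_2$. The pairs $(\eta^+,q^+)$ at the levels $V_2+k$ and $V_2+k+h$ are $O(D^2/k)$. After multiplication by a cutoff, their sources satisfy $\|s_+\|\lesssim E/k$, by Lemma \ref{lem:ent}(d). By \eqref{eq:det} and Lemma \ref{lem:ent}(c), for fixed concentric balls $B^1\Subset B^2\Subset B_1$,
\[
h^3\,|\{y>k+2h\}\cap B^1|\lesssim E^2k^{-2}+|\{y>k+\bar r\}\cap B^2| .
\]
Take $h=\bar r/4$ and lower $k$ from the top of the range in finitely many steps of size $\bar r/2$. We get $|\{y>\bar r\}|\lesssim E^2$ on a ball slightly larger than $B'$. Then $h=k$ gives $|\{y>3k\}\cap B'|\lesssim E^2k^{-5}$. The same holds for $-y$ and for $w_1$, which proves the second bound. It implies $\int_{B'}D^3\lesssim kE+E^2k^{-2}$, and we choose $k=E^{1/3}$.
\end{proof}

\section{Almost constant solutions in a backward cone}\label{sec:cone}

In this section and the next, a state $V$ is fixed. We put
\begin{gather*}
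c=\lambda_2(V)-\lambda_1(V),\qquad X=x-\lambda_2(V)t,\qquad Y=\lambda_1(V)t-x,\\
v=\partial_{w_2}\lambda_2(V)\,(w_2-V_2),\qquad\hat v=-\partial_{w_1}\lambda_1(V)\,(w_1-V_1),\qquad D=|w-V| .
\end{gather*}
The backward cone is $\{X>0,\,Y>0\}$. We use $(t,X)$ as coordinates and compute fluxes in this frame. Levels are measured in units of $v$, so that $\eta_k^\pm\approx(v-k)_\pm$.

Multiplying \eqref{eq:sys} by suitably normalized left eigenvectors at $V$ gives two conservation laws, $g_t+S_X=0$ and $\hat g_t+\hat S_X=0$, where
\begin{equation}\label{eq:gS}
g=v+O(D^2),\qquad S=\tfrac12v^2+O(|\hat v|D+D^3),
\end{equation}
and $\hat g=\hat v+O(D^2)$, $\hat S=-c\hat v+O(D^2)$. Let $H$ be the Lipschitz Hamiltonian of the second law, so that $H_X=\hat g$ and $H_t=-\hat S$.

Write $\lambda_2=\lambda_2(V)+v+\alpha\hat v+O(D^2)$ and put $Z=X-\alpha H/c$. Then $Z_t=-\alpha\hat v+O(D^2)$ and $Z_X=1+O(D)$. In terms of $Z$ the speed of the second family does not depend on $\hat v$ to first order: by Lemma \ref{lem:ent}(b),
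\begin{equation}\label{eq:Z}
\pm\big(\eta_k^\pm\,(Z_t-k)+q_k^\pm Z_X\big)\ge-C(D+|k|)^3 .
\end{equation}
We use $Z$ only inside test functions, so it need not be monotone in $X$.

Let $L_i=\partial_t+\lambda_i(V)\partial_x$. Thus $L_2X=L_1Y=0$ and $L_2Y=L_1X=-c$. Expanding the relative entropy, we find constants $c_1,c_2\approx1$ such that, for Lipschitz test functions $\chi$,
\begin{equation}\label{eq:energy}
\int\chi\dif\mu=\iint\big(c_2v^2L_2\chi+c_1\hat v^2L_1\chi\big)+O\Big(\iint D^3|\nabla\chi|\Big).
\end{equation}

\begin{defi}
A \emph{strip} of width $W$ is a set $\{X_0<X<X_0+W\}$, called an $X$-strip, or a set $\{Y_0<Y<Y_0+W\}$. For $r>0$ and $0<\psi\le1$ let
\begin{gather*}
K(r,\psi)=\{-2r\le t\le-r,\ X\ge-\psi r,\ Y\ge-\psi r\},\\
F(V,r,\psi)=\sup_\Sigma\frac1{\psi^3r^2}\iint_{\Sigma\cap K(r,\psi)}D^2,
\end{gather*}
where $\Sigma$ ranges over the strips of width $\psi r$.
\end{defi}

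A bound on $F$ says that $u-V$ has size $\psi$, in the mean, on each strip whose width is the distance that a wave of this size gains in time $r$. Until the end of Section \ref{sec:liou} we assume that
\begin{equation}\label{eq:H}
F(V,r,\psi)\le C_1\qquad\text{for all dyadic }r\in[\varphi^4,\varphi^{-4}]\text{ and all }\psi\in[\varphi,1],
\end{equation}
where $u$ is an entropy solution in a ball containing the sets involved. In these two sections constants may depend on $C_1$, and $\varphi$ is small depending on $C_1$. We call a set \emph{$\psi$-inner at scale $r$} if $-t\approx r$ and $X,Y\ge-C\psi r$ on it.

We use the following test functions, written for $r=1$. Let $A$ be piecewise linear: it rises from $0$ to $1$ on $(-2\psi,-\psi)$, equals $1$ on $(-\psi,3c)$, and falls to $0$ on $(3c,6c)$. Let $\zeta(t)$ be nonincreasing, equal to $1$ for $t\le-1$ and to $0$ for $t\ge-1/2$. For $0\le X_0\le3c$ put
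\begin{equation}\label{eq:chi}
\chi=A(X-X_0)A(Y)\zeta(t).
\end{equation}
Then $L_1\chi,L_2\chi\le C$, and $L_2\chi\le0$ unless $3c<Y<6c$.

\begin{lemma}\label{lem:basic}
Let $\varphi\le\psi\le\varphi^{1/3}$, $\varphi^3\le r\le\varphi^{-3}$ and $W\ge\psi r$. Let $\Sigma$ be $\psi$-inner at scale $r$ and contained in a strip of width $W$. Then
\begin{equation}\label{eq:basic}
\iint_\Sigma D^2\lesssim\psi^2rW,\qquad\iint_\Sigma D^3\lesssim\psi^{7/3}rW,\qquad\mu(\Sigma)\lesssim\psi^2r,
\end{equation}
and $H$ oscillates by at most $C\psi^{1/3}W$ on each horizontal segment in $\Sigma$. If the strip is an $X$-strip and $1\le M\le\psi^{-1/2}$, then
\begin{equation}\label{eq:UI}
\iint_{\Sigma\cap\{|v|>M\psi\}}v^2\lesssim M^{-1}\psi^2rW .
\end{equation}
\end{lemma}

\begin{proof}
Take $r=1$. The first bound is \eqref{eq:H}. In particular $D^2$ has mean $\lesssim\psi$ on each ball of radius $\psi$ near $\Sigma$. Cover $\Sigma$ by such balls. Lemma \ref{lem:loc} gives the second bound, and also
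\begin{equation}\label{eq:wild}
|\Sigma\cap\{D\gtrsim\bar r\}|\lesssim\psi^3W .
\end{equation}
Since $|\nabla H|^3\lesssim D^2$, Morrey's inequality on these balls gives the bound on $H$. The function \eqref{eq:chi} satisfies $\iint D^2|\nabla\chi|\lesssim\psi^2$. Hence $\mu(K(1,\psi))\lesssim\psi^2$, and the third bound follows by covering $\Sigma$ with boundedly many sets $K(r',C\psi)$.

For \eqref{eq:UI} we may assume $W=\psi$. Take a cutoff $\chi_1(X)\chi_2(t)$ which equals $1$ on $\Sigma$ and has $\psi$-inner support in an $X$-strip of width $3\psi$. We can arrange $|\chi_1'|\lesssim1/\psi$ and $\chi_2'\le C$; no lower bound on $\chi_2'$ is needed. For $k\ge0$ we have $0\le\eta_k^+\lesssim D$ and $|q_k^+|\lesssim D^2$. So the source of the localized pair satisfies
\[
\|s_+\|\lesssim\psi^2+\iint D+\psi^{-1}\iint D^2\lesssim\psi^2 ,
\]
with integrals over the support of the cutoff. Apply \eqref{eq:det} to the levels $0$ and $k$, and use Lemma \ref{lem:ent}(c) and \eqref{eq:wild}. We get $k\iint_\Sigma v(v-k)_+\lesssim\psi^4$. Now take $k=M\psi/2$. Negative values of $v$ are treated with $\eta^-$.
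\end{proof}

\subsection{A one-sided estimate}
If low values of $v$ lie to the left of high values, then backward in time the two must meet. The corresponding entropies have disjoint supports and cannot cross, so the configuration must have been created by dissipation. The next proposition quantifies this.

\begin{prop}\label{prop:ol}
Let $\varphi\le\psi\le\varphi^{1/2}$, $\varphi^2\le r\le\varphi^{-2}$, and $\Lambda=\psi^{-\sigma}$ with a fixed $\sigma\in(0,1/60]$. Let $\ell\gtrsim\psi r$ be such that $T:=\Lambda\ell/\psi\le\varphi^{-5/2}$, and let $I$ be an interval with $|I|\lesssim\ell$. For almost every time $t_1$ at which the $\ell$-neighbourhood of $I$ is $\psi$-inner at scale $r$,
\begin{equation}\label{eq:ol}
\frac1{\ell^2}\iint_{\substack{X,X'\in I\\X<X'}}\big(v(t_1,X')-v(t_1,X)\big)_+\lesssim\frac\psi\Lambda+\Lambda^{10}\,\frac{\mu(\mathcal R)}\ell+\frac1{\Lambda\psi\ell}\int_Iv(t_1,\cdot)^2,
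\end{equation}
where $\mathcal R=\{t_1-CT\le t\le t_1,\ \operatorname{dist}(X,I)\le\ell/2+\Lambda^2\psi|t|\}$.
\end{prop}

\begin{proof}
Take $r=1$, write $I=[X_1,X_2]$, and put $\psi'=\Lambda^2\psi$. At each scale $1\lesssim\rho\lesssim T$ the set $\mathcal R$ is $\psi'$-inner. This remains true if the distance in its definition is doubled. Its width is $W\approx\ell+\psi'\rho\lesssim\Lambda^3\ell$. Fix levels $k,k'$ with $|k|,|k'|\le\Lambda\psi$ and $k'-k\ge\psi/\Lambda$.

\step1 We collect some bounds in $\mathcal R$. By \eqref{eq:basic},
\begin{equation}\label{eq:cubic}
\iint_{\mathcal R}(D+\Lambda\psi)^3\lesssim\Lambda^9\psi^{4/3}\ell^2 .
\end{equation}
Next, test Lemma \ref{lem:ent}(d) with a cutoff of width $W$ which rises during a time $\rho$. The three resulting terms are $\lesssim\psi'^2\rho+\psi'W+\psi'^2\rho$. So on almost every time slice of $\mathcal R$,
\begin{equation}\label{eq:mass}
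\int(\eta_k^-+\eta_{k'}^+)\dif X\lesssim\psi'W\lesssim\Lambda^5\psi\ell .
\end{equation}
By Lemma \ref{lem:basic}, $Z-X$ oscillates on each slice by at most $C\Lambda^4\psi^{1/3}\ell\le\ell/100$. Since $|H_t|\lesssim D$, \eqref{eq:basic} and the Cauchy--Schwarz inequality show that the mean of $H$ over $[X_1,X_1+\ell]$ changes by at most $C\Lambda\psi|t|$ between the times $t$ and $t_1$. After adding a constant to $H$,
\begin{equation}\label{eq:ZX}
|Z-X|\le\ell/100+C\Lambda\psi|t|\ \text{ in }\mathcal R,\qquad|Z-X|\le\ell/100\ \text{ at }t=t_1 .
\end{equation}

\step2 Let $\beta_1$ rise linearly from $0$ to $1$ on $[X_1-\ell/5,X_1-\ell/10]$. Let $\beta_2$ fall linearly from $1$ to $0$ on $[X_2+\ell/10,X_2+\ell/5]$. Both are constant elsewhere. We apply \eqref{eq:inter} to
\[
a_1=\chi\,\beta_1\big(Z-k(t-t_1)\big)\,\eta_k^-,\qquad a_2=\chi\,\beta_2\big(Z-k'(t-t_1)\big)\,\eta_{k'}^+
\]
and the corresponding fluxes. Here $\chi$ is a cutoff supported in $\mathcal R$, equal to $1$ except very near its lateral sides.

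Suppose that $X<X'$ lie on one slice, with $\beta_1\ne0$ at $X$ and $\beta_2\ne0$ at $X'$. Since $Z(X)\le Z(X')+\ell/100$, we get $(k'-k)(t_1-t)\le|I|+\ell$. Also $Z-k(t-t_1)$ is within $\ell/4$ of $I$ at both points. The first fact shows that the double integral in \eqref{eq:inter} vanishes at time $t_1-CT$. The second, with \eqref{eq:ZX}, shows that $\chi=1$ near both points, so the terms containing $\nabla\chi$ do not contribute.

The term $a_1b_2-a_2b_1$ vanishes because $k<k'$. By \eqref{eq:Z} and Lemma \ref{lem:ent}(d), the remaining sources are at most $C\mu+C\ell^{-1}(D+\Lambda\psi)^3$. They are multiplied by nonnegative factors, which are bounded in \eqref{eq:mass}. Hence, at time $t_1$,
\[
\iint_{\substack{X,X'\in I\\X<X'}}(k-v(X))_+(v(X')-k')_+\lesssim\Lambda^5\psi\ell\,\big(\mu(\mathcal R)+\Lambda^9\psi^{4/3}\ell\big).
\]

\step3 Let $\tilde v$ be the truncation of $v$ to $[-\Lambda\psi,\Lambda\psi]$, and let $y=(\tilde v(X')-\tilde v(X)-\psi/\Lambda)_+$. Integration over the admissible $k,k'$ gives
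\[
\ell^{-2}\iint y^4\lesssim\Lambda^7\psi^3\big(\mu(\mathcal R)/\ell+\Lambda^9\psi^{4/3}\big).
\]
To conclude, use $y\le\psi/\Lambda+(\Lambda/\psi)^3y^4$, $\Lambda^{20}\psi^{1/3}\le1$, and $|v-\tilde v|\le v^2/(\Lambda\psi)$.
\end{proof}

\subsection{Improved dissipation}
For a single interval, the bound on $\mu$ in \eqref{eq:basic} is not enough to make \eqref{eq:ol} useful. It is enough on average over the interval, and this leads to a better bound on $\mu$.

\begin{prop}\label{prop:diss}
Let $\varphi\le\psi\le\varphi^{2/3}$ and $\varphi^{3/2}\le r\le\varphi^{-3/2}$. If $\Sigma$ is $\psi$-inner at scale $r$, then $\mu(\Sigma)\lesssim\psi^{2+1/120}\,r$.
\end{prop}

\begin{proof}
By covering and scaling it suffices to bound $\int\chi\dif\mu$, with $\chi$ as in \eqref{eq:chi} and $X_0=0$. Let $\Lambda=\psi^{-1/60}$ and $\ell=\Lambda\psi$, so that $T=\Lambda^2$. The error term in \eqref{eq:energy} is $O(\psi^{7/3})$. By symmetry it is enough to show
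\begin{equation}\label{eq:goal}
\iint v^2L_2\chi\lesssim\psi^2\Lambda^{-1/2}.
\end{equation}

\step1 Let $G=\{2\ell<X<6c,\ 3c<Y<6c\}$. Apply \eqref{eq:ol} to $I=[X_1,X_1+2\ell]$ and integrate in $X_1\ge\ell$ and in $t_1$. Each point belongs to $\mathcal R$ for a set of $X_1$ of measure $\lesssim\Lambda^3\ell$. By \eqref{eq:basic}, the union of these regions has $\mu$-measure $\lesssim\Lambda^6\psi^2$. Thus
\[
\frac1\ell\int_0^\ell\iint_G\big(v(t,X+h)-v(t,X)\big)_+\dif X\dif t\dif h\lesssim\frac\psi\Lambda+\Lambda^{19}\psi^2\lesssim\frac\psi\Lambda .
\]
Without the positive part, the inner integral reduces to boundary terms of size $O(\ell\psi)$. Since $|y|=2y_+-y$, the same bound holds with absolute values.

\step2 Let $\theta$ be a smooth probability density on $(0,\ell)$, obtained by rescaling a fixed one. Put $p(X)=\int g(t_0,X+h)\theta(h)\dif h$, where $t_0$ is a fixed time preceding the support of $\chi$. By $g_t+S_X=0$ and \eqref{eq:basic}, this average changes by $O(\psi^2/\ell)=O(\psi/\Lambda)$ if $t_0$ is replaced by a later time at which $[X,X+\ell]$ is in the cone. Averaging over such times gives $|p|\lesssim\psi$. The same argument with $\theta'$ gives $|p'|\lesssim\psi/\ell=1/\Lambda$. By Step 1, $\iint_G|v-p|\lesssim\psi/\Lambda$.

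Cut $p$ off on $(2\ell,3\ell)$ so that it vanishes for $X\le2\ell$. Using \eqref{eq:UI} with $M=\Lambda^{1/2}$, and \eqref{eq:basic} where $X<3\ell$, we obtain
\[
\iint_{\{L_2\chi>0\}}(v-p)^2\lesssim M\psi^2/\Lambda+\psi^2/M+\ell\psi^2\lesssim\psi^2\Lambda^{-1/2}.
\]

\step3 Write $v^2=(v-p)^2+2pv-p^2$ in \eqref{eq:goal}. The first term is controlled by Step 2, because $L_2\chi\le C$. The last integrates to zero, because $L_2p=0$. Finally,
\[
\iint pv\,L_2\chi=-\iint S\,\partial_X(p\chi)+O(\psi^3)=O(\psi^2/\Lambda).\qedhere
\]
\end{proof}

From now on we fix
\[
\kappa=1/2500,\qquad\Lambda=\varphi^{-\kappa}.
\]

\begin{coro}\label{cor:mon}
Let $\varphi\le r\lesssim1$, $\varphi r\lesssim\ell\lesssim r$ and $|I|\lesssim\ell$. Then
\[
\frac1{r\ell^2}\int\iint_{\substack{X,X'\in I\\X<X'}}\big(v(t,X')-v(t,X)\big)_+\dif X\dif X'\dif t\lesssim\frac\varphi\Lambda,
\]
where $t$ ranges over the times at which the $\ell$-neighbourhood of $I$ is $\varphi$-inner at scale $r$.
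\end{coro}

\begin{proof}
Use \eqref{eq:ol} with $\psi=\varphi$. By Proposition \ref{prop:diss}, summed over dyadic scales,
\[
\mu(\mathcal R)\lesssim(\Lambda^2\varphi)^{2+1/120}\,T\le\Lambda^6\varphi^{1+1/120}\ell,
\]
and $\Lambda^{17}\varphi^{1/120}\le1$. The time average of the last term in \eqref{eq:ol} is $O(\varphi/\Lambda)$ by \eqref{eq:basic}.
\end{proof}

\section{A Liouville-type theorem in the cone}\label{sec:liou}

For $|j|\le2\log_2(1/\varphi)$ let $r_j=2^{-j}$, and let $m_j$ be a probability density on $\R^2$ with
\begin{equation}\label{eq:mj}
|\nabla m_j|\lesssim r_j^{-3},\qquad\operatorname{supp}m_j\subset\{0.4\,cr_j\le X,Y\le0.6\,cr_j\}.\end{equation}
The vectors $V^j=\iint w(u)\,m_j$ are averages of the Riemann invariants along the axis of the cone. The following theorem says that they are almost increasing in $j$, and that if they are almost constant then so is the solution in the whole cone.

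\begin{thm}\label{thm:liou}
There is $C_0$, depending only on the system, such that the following holds under \eqref{eq:H} when $\varphi$ is small enough.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $V^1_i\ge V^0_i-C\varphi^{1+\kappa}$ for $i=1,2$.
\item If $|V^j-V|\le\varphi^{1+\kappa}$ for all $j$, then $F(V,1,\varphi^{1+\kappa/16})\le C_0$.
\end{enumerate}
\end{thm}

\begin{proof}
\step1 We prove (i). Call \emph{$\ell$-weight} a probability density $\theta(X)$ with support of length $\lesssim\ell$ and with $|\theta'|\lesssim\ell^{-2}$. Write $\langle\theta\rangle(t)=\int v(t,X)\theta(X)\dif X$. Let $\theta$ and $\tilde\theta$ be $\ell$-weights in an interval $I$ as in Corollary \ref{cor:mon}, with $\theta$ supported to the left of $\tilde\theta$. Then
\begin{equation}\label{eq:order}
\frac1r\int\big(\langle\tilde\theta\rangle-\langle\theta\rangle\big)_+\dif t\lesssim\frac\varphi\Lambda .
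\end{equation}
By \eqref{eq:gS} and \eqref{eq:basic}, for $\ell\gtrsim\varphi r$ there is a number $\bar\theta$ such that
\begin{equation}\label{eq:transp}
\frac1r\int\big|\langle\theta\rangle-\bar\theta\big|\dif t\lesssim\frac{\varphi^2r}\ell,
\end{equation}
the integral being over the times at which $\operatorname{supp}\theta$ is $\varphi$-inner at scale $r$. Indeed, $\int g\theta\dif X$ varies by at most $\iint|S\theta'|\lesssim\varphi^2r/\ell$ over these times.

The marginal $\theta_j(X)=\int m_j\dif t$ is an $r_j$-weight. The same conservation law, summed over the dyadic scales between $r_j$ and $r$, shows that for $\varphi r\lesssim r_j\lesssim r$ we may take $\ell=r_j$ and $\bar\theta_j=v(V^j)$ in \eqref{eq:transp}. Since $\theta_1$ is supported to the left of $\theta_0$, \eqref{eq:order} and \eqref{eq:transp} give $v(V^1)\ge v(V^0)-C\varphi/\Lambda$. This is (i).

\step2 Assume now the hypothesis of (ii), and put $\epsilon=\varphi\Lambda^{-1}\log(1/\varphi)$. Let $1/\Lambda\le r\lesssim1$ and $0\le X_0\lesssim r$, and let
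\[
\Sigma=\{X_0<X<X_0+\varphi r,\ -2r<t<-r,\ Y>r/\Lambda\}.
\]
We claim that
\begin{equation}\label{eq:pinch}
\frac1{\varphi r^2}\iint_\Sigma v_-\lesssim\epsilon,\qquad\frac1{\varphi r^2}\iint_\Sigma v_+\lesssim\epsilon+\frac{\varphi^2r}{X_0+\varphi r}.
\end{equation}

To the right of $(X_0,X_0+\varphi r)$ place consecutive intervals of lengths $2\varphi r,4\varphi r,\dots$, until the length is comparable to $r$, and put a weight on each. End this chain with $\theta_j$, where $r_j\approx r$ is large enough for $\theta_j$ to lie to the right of the others. Two consecutive members, of size about $\ell$, lie in an interval of length $\lesssim\ell$ whose distance from $\{X=0\}$ is $\gtrsim\ell$. So \eqref{eq:order} applies to them. Corollary \ref{cor:mon} also compares $v$ itself on $\Sigma$ with the first weight.

As long as the lengths are at most $\Lambda\varphi r$, we make these comparisons at the times of $\Sigma$. The intervals then stay inside the cone, since $\Lambda\varphi\ll1/\Lambda$. At length $\Lambda\varphi r$ we use \eqref{eq:transp}, at a cost $O(\varphi/\Lambda)$, to pass to earlier times $-t\approx r$ at which the rest of the chain is well inside the cone. The last member has $\langle\theta_j\rangle=O(\varphi/\Lambda)$ in the mean, by Step 1 and the hypothesis. There are $O(\log(1/\varphi))$ links, and the first bound in \eqref{eq:pinch} follows.

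The second bound follows from \eqref{eq:basic} if $X_0\lesssim\varphi r$. Otherwise we build the same kind of chain to the left, inside $\{X>X_0/2\}$, until the length is comparable to $X_0$. We end it with $\theta_j$, where $r_j\approx X_0$ is small enough. Now \eqref{eq:transp} gives $\langle\theta_j\rangle=O(\varphi/\Lambda+\varphi^2r/X_0)$ in the mean. This proves \eqref{eq:pinch}.

\step3 We pass to $L^2$. Let $L=\Lambda^{1/2}$ and $\omega=\varphi^2L^{-1/2}$. For $X_0\ge L\varphi r$, both bounds in \eqref{eq:pinch} are $O(\varphi/L)$. Apply \eqref{eq:UI} with $M=L^{1/2}$. The part $Y\le r/\Lambda$ of the strip has area $\lesssim\varphi r^2/\Lambda$, and $|v|\le M\varphi$ outside the set controlled by \eqref{eq:UI}. So for the $\varphi$-inner part of an $X$-strip of width $\varphi r$,
\begin{equation}\label{eq:own}
\iint v^2\lesssim\omega\,\varphi r^2\qquad\text{if }X\ge L\varphi r\text{ on the strip}.
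\end{equation}
The remaining region $X\lesssim L\varphi r$ carries $\iint v^2\lesssim L\varphi^3r^2$. Adding up, and arguing in the same way for $\hat v$, we get $\iint D^2\lesssim\omega r^2$ on every $\varphi$-inner set at scale $r$.

Now use \eqref{eq:energy} with the function \eqref{eq:chi}, rescaled to scale $r$, and with $\psi=\varphi$. The left side is nonnegative, the positive parts of $L_i\chi$ are $O(1/r)$, and $L_1\chi\le-c/(\varphi r)$ on the part of $K(r,\varphi)$ where $A(X-X_0)$ rises. Therefore, for every $X$-strip $\Sigma$ of width $\varphi r$ and $1/L\lesssim r\lesssim1$,
\begin{equation}\label{eq:cross}
\iint_{\Sigma\cap K(r,\varphi)}\hat v^2\lesssim\omega\,\varphi r^2 .
\end{equation}

\step4 We extend \eqref{eq:own} up to the side $X=0$. Let $0\le X_0\le16L\varphi$. Let $a(X)$ rise linearly from $0$ to $1$ on $(X_0,X_0+\varphi)$ and fall linearly to $0$ on $(32L\varphi,64L\varphi)$. Let $b(t)$ rise linearly from $0$ to $1$ on $(-16,-8)$ and fall linearly to $0$ on $(-2/L,-1/L)$. Testing $g_t+S_X=0$ with $ab$ gives
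\[
\frac1\varphi\iint_{X_0<X<X_0+\varphi}bS=\frac1{32L\varphi}\iint_{32L\varphi<X<64L\varphi}bS-\iint ab'g .
\]
The first term on the right is $O(\omega)$, by \eqref{eq:own} and \eqref{eq:cross} summed over dyadic scales. In the second we may replace $g$ by $v$, with an error $O(L\varphi^3)$. Where $b'>0$ we use the first bound in \eqref{eq:pinch}. Where $b'<0$ we use the second, with $r=1/L$. This gives
\[
-\iint ab'v\lesssim\epsilon L\varphi+L^{-1}\varphi^2\log(1/\varphi)\lesssim\omega .
\]
By \eqref{eq:gS},
\begin{equation}\label{eq:Slow}
S\ge\tfrac14v^2-C\hat v^2-CD^3 .
\end{equation}
Using \eqref{eq:cross} and \eqref{eq:basic} again, we conclude that
\begin{equation}\label{eq:inside}
\iint D^2\lesssim\omega\varphi
\end{equation}
on the part of any $X$-strip of width $\varphi$ where $-4\le t\le-1/2$, $X\ge0$ and $Y\ge-\varphi/2$.

\step5 It remains to cross the side. Put $\varphi'=\varphi L^{-1/8}=\varphi^{1+\kappa/16}$, so that $\omega\varphi=o(\varphi'^3)$ as $\varphi\to0$. Test $g_t+S_X=0$ with $(1-|X|/\varphi')_+\,b(t)^2$, where now $b$ is a fixed cutoff supported in $(-4,-1/2)$ and equal to $1$ on $[-2,-1]$. Let $N=\iint_{-\varphi'<X<0}b^2v^2$. By \eqref{eq:Slow}, \eqref{eq:cross}, \eqref{eq:inside} and \eqref{eq:basic},
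\[
\frac N{4\varphi'}\le o(\varphi'^2)+2\|b'\|_\infty\iint_{-\varphi'<X<0}b|v|\le o(\varphi'^2)+4\|b'\|_\infty(\varphi'N)^{1/2}.
\]
Hence, for small $\varphi$, $N\le C\varphi'^3$ with $C$ independent of $C_1$. Together with \eqref{eq:cross} and \eqref{eq:inside}, this bounds the contribution of the $X$-strips to $F(V,1,\varphi')$. The other strips are treated by reflection.
\end{proof}

\section{Summation over scales}\label{sec:sum}

For an entropy solution in $B_1$ put
\[
\osc(r)=\inf_V\fint_{B_r}|w(u)-V|^2 .
\]

\begin{prop}\label{prop:sum}
There are $\delta_*,\gamma_0>0$ with the following property. If $\osc(r)\le\delta_*^2$ for all $r\le1$, then there are probability densities $m_j\lesssim4^j$, supported in $B_{2^{-j}}$ for $j\ge0$, whose averages $V^j=\iint w(u)\,m_j$ satisfy
\begin{equation}\label{eq:BV}
\sum_{j\ge0}|V^{j+1}-V^j|\lesssim\max_{i=1,2}\,\sup_{j\ge0}\,(V^j_i-V^0_i)+\osc(1)^{\gamma_0} .
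\end{equation}
\end{prop}

\begin{proof}
\step1 Let $r_j=r_02^{-j}$, with $r_0$ so small that $K(r_j,1)\subset B_{2^{-j}}$ for every reference state. Let $U^j$ be the mean of $w(u)$ on $B_{2^{-j}}$. Let $m_j$ be a standard bump, of radius a small multiple of $r_j$, centred at
\[
t=-r_j,\qquad x=-\tfrac12r_j\big(\lambda_1(U^j)+\lambda_2(U^j)\big).
\]
Then \eqref{eq:mj} holds for every $V$ close enough to $U^j$. Define
\begin{gather*}
a_j=\sum_i|V_i^{j+1}-V_i^j|,\qquad a_j^-=\sum_i(V_i^{j+1}-V_i^j)_-,\\
e_j=\inf\{e>0:\ F(V^j,r_j,\psi)\le C_0\text{ for all }\psi\in[e,1]\}.
\end{gather*}
Since $F(V^j,r_j,\psi)\lesssim\psi^{-3}\osc(2^{-j})$, we have
\begin{equation}\label{eq:apriori}
e_j+a_j+|V^j-U^j|\lesssim\osc(2^{-j})^{1/3}.
\end{equation}

Set $s=\kappa/64$, $\nu=s/8$ and $q=(1+\kappa)/(1+4s)>1$. We use a slowly varying envelope, in the manner of \cite{Tao01}:
\[
\beta_j=2^{-\nu j}+\sup_{l\ge0}2^{-\nu|l-j|}(e_l^q+a_l).
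\]
We consider $j\ge j_0\ge J$. By \eqref{eq:apriori}, $\beta_j$ is as small as we please if $J$ is large and $\delta_*$ is small. Put $n_j=4\log_2(1/\beta_j)$, which is at most $j$, and $A_j=\sum_{|l-j|\le n_j}a_l$.

\step2 We claim that for $j\ge J$,
\begin{equation}\label{eq:rec}
a_j^-\lesssim\beta_j^{1+2s},\qquad e_j^q\le\beta_j^{1+2s}+A_j .
\end{equation}
Let $\varphi_j=\beta_j^{(1-s)/q}$. For $|l-j|\le n_j$ we have $e_l^q+a_l\le\beta_j^{1-4\nu}$. Hence $e_l<\varphi_j$ and $|V^l-V^j|\le A_j\le\varphi_j$.

Let $\varphi\ge\varphi_j$ and $\psi\ge\varphi$. A strip of width $\psi r_l$ for the state $V^j$ lies, at scale $r_l$, in a strip of width $C\psi r_l$ for the state $V^l$. The same holds for the sets $K(r_l,\psi)$. So, after rescaling by $r_j$, hypothesis \eqref{eq:H} holds with $V=V^j$ and with $C_1$ depending only on the system. Let $\varphi_*$ be the corresponding smallness threshold in Theorem \ref{thm:liou}.

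Part (i) of that theorem, with $\varphi=\varphi_j$, gives the first bound in \eqref{eq:rec}, because
\[
\varphi_j^{1+\kappa}=\beta_j^{(1-s)(1+4s)}\le\beta_j^{1+2s}.
\]
Part (ii) gives $F(V^j,r_j,\varphi^{1+4s})\le C_0$ whenever $\varphi\le\varphi_*$ and $\varphi^{1+\kappa}\ge\beta_j^{1+2s}+A_j$. The range $\psi\ge\varphi_*^{1+4s}$ is covered by \eqref{eq:apriori} if $\delta_*$ is small. This gives the second bound.

\step3 Fix $p\in[2^{-\nu/2},1)$. The weights $p^j$ make all the following sums finite, and the constants will not depend on $p$. Let
\[
\tau=2^{-\nu j_0}+\sum_{l<j_0}(e_l+a_l),\qquad\mathcal A=\sum_{j\ge0}p^ja_j,\qquad\mathcal B=\sum_{j\ge j_0}p^j\beta_j^{1+s}.
\]
By the definition of $\beta_j$ and by \eqref{eq:rec},
\[
\mathcal B\lesssim\tau+\sum_{j\ge j_0}p^j(e_j^q+a_j)^{1+s}\lesssim\tau+\sum_{j\ge j_0}p^j\beta_j^s\big(\beta_j^{1+2s}+A_j\big).
\]
The terms $\beta_j^{1+3s}$ are absorbed by the left side. If $|l-j|\le n_j$, then $\beta_j^s\le2^{-s|l-j|/4}$, so $\sum p^j\beta_j^sA_j\lesssim\mathcal A$. Thus $\mathcal B\lesssim\tau+\mathcal A$.

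On the other hand, $a_j=\sum_i(V_i^{j+1}-V_i^j)+2a_j^-$. Summing by parts and using \eqref{eq:rec}, we get
\[
\mathcal A\le\sum_i\sup_j(V_i^j-V_i^0)+2\tau+C\,\mathcal B\,\sup_{j\ge j_0}\beta_j^s .
\]
The last factor is small, so $\mathcal A\lesssim\max_i\sup_j(V_i^j-V_i^0)+\tau$. Now let $p\to1$. By \eqref{eq:apriori}, $\tau\lesssim2^{-\nu j_0}+(4^{j_0}\osc(1))^{1/3}$, and we optimize in $j_0\ge J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leb}]
Let $P\notin\mathbf J$. We use the following consequence of the Liouville theorem of \cite{AMT25}, proved there: every point outside $\mathbf J$ has vanishing mean oscillation. Since $u$ is bounded, this means that $\osc(r)\to0$ on balls centred at $P$. After rescaling, Proposition \ref{prop:sum} applies. The right side of \eqref{eq:BV} is finite because $\mathcal U$ is bounded, so $V^j$ converges to a state $V^\infty$. Finally,
\[
\fint_{B_{2^{-j}}(P)}|w(u)-V^\infty|^2\lesssim\osc(2^{-j})+|V^j-V^\infty|^2\longrightarrow0 .\qedhere
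\]
\end{proof}

\section{From Lebesgue points to continuity}\label{sec:cont}

By \eqref{eq:BV}, the averages can move only if they move upward. Under \eqref{eq:GL} upward motion is excluded by a De Giorgi iteration, as in \cite{Sil19,Gol23}.

\begin{lemma}\label{lem:DG}
Assume \eqref{eq:GL} and let $\varepsilon>0$. If $u$ is an entropy solution in $B_1$ and $\int_{B_1}|u-V|$ is small enough, depending on $\varepsilon$, then $w_i(u)\le V_i+\varepsilon$ a.e.\ in $B_{3/4}$ for $i=1,2$.
\end{lemma}

\begin{proof}
Let $h=\min(\varepsilon,\bar r)/2$. Suppose that $w_2\le k$ in $B_R$ for some $k\ge V_2+\varepsilon$, and let $R'<R$. Put
\[
k_n=k-h(1+2^{-n}),\qquad R_n=R'+2^{-n}(R-R'),\qquad I_n=\iint_{B_{R_n}}(w_2-k_n)_+ .
\]
Multiply the pairs $(\eta^+,q^+)$ at the levels $k_n$ and $k_{n+1}$ by a cutoff between $B_{R_{n+1}}$ and $B_{R_n}$. By Lemma \ref{lem:ent}(e), their sources satisfy $\|s_+\|\le C2^nI_n$. Since $k-k_n\le\bar r$, Lemma \ref{lem:ent}(c) and \eqref{eq:det} give $I_{n+1}\le C\,16^nI_n^2$, with $C$ depending on $h$ and $R-R'$.

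As $k_0\ge V_2$, the number $I_0$ is small, and hence $I_n\to0$. So $w_2\le k-h$ in $B_{R'}$. Starting from the top of the range of $w_2$, finitely many repetitions prove the claim. The same argument applies to $w_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Take $r=1$, and let $D=|w(u)-V|$ and $E=\int_{B_1}D^2$. Fix a small $\delta_1\le\varepsilon$, to be chosen in terms of $\delta_*$.

\step1 Call a Lebesgue point $P\in B_{5/8}$ \emph{good} if $\fint_{B_\rho(P)}D^2\le\delta_*^2$ for all $\rho\le1/8$. At a good point, Proposition \ref{prop:sum} applies in $B_{1/8}(P)$, and $V^j\to w(u(P))$. We have $|V^0-V|\lesssim E^{1/2}$, and Lemma \ref{lem:DG} bounds $V_i^j-V_i$ from above. By \eqref{eq:BV}, if $E$ is small enough then
\begin{equation}\label{eq:good}
D(P)\le\delta_1/2\qquad\text{at every good point.}
\end{equation}

\step2 Let $\rho_n=2^{-n}/100$. We show by induction that
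\begin{equation}\label{eq:ind}
\fint_{B_{\rho_n}(P)}D^2\le\delta_1^2\qquad\text{for all }P\in B_{1/2+4\rho_n}.
\end{equation}
For $n=0$ this holds if $E$ is small. Assume it up to $n$. Let $P\in B_{1/2+4\rho_{n+1}}$ and $B=B_{\rho_{n+1}}(P)$.

On balls centred in $B$ with radius between $\rho_n/4$ and $1/8$, the mean of $D^2$ is at most $C\delta_1^2\le\delta_*^2$. By Lemma \ref{lem:loc},
\[
|\{D>\delta_*/2\}\cap B_{3\rho_n/4}(P)|\lesssim\delta_1^4\delta_*^{-5}\rho_n^2 .
\]
The weak $L^1$ bound for the maximal function then shows that the points of $B$ which are not good have measure $\lesssim\delta_1^4\delta_*^{-7}\rho_n^2$. By \eqref{eq:good},
\[
\fint_BD^2\le\delta_1^2/4+C\delta_1^4\delta_*^{-7}\le\delta_1^2
\]
if $\delta_1$ is small. This proves \eqref{eq:ind}. Letting $n\to\infty$, we get $D\le\delta_1$ a.e.\ in $B_{1/2}$. Since $|u-V|\approx D$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
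Part (a) follows from Theorems \ref{thm:leb} and \ref{thm:eps}.

For (b) we use \cite[Theorem 1.6]{Tal26}: there are Borel functions $u^\pm$ such that, for almost every $t$,
\[
\lim_{r\to0}\frac1{r^2}\iint_{B_r(t,\gamma(t))\cap\{\pm(x-\gamma(t'))>0\}}|u(t',x)-u^\pm(t)|\dif x\dif t'=0 .
\]
Fix such a $t$, for which moreover $(t,x)$ is a Lebesgue point of $u$ for almost every $x$. Since $\gamma$ is Lipschitz, there is $c_0>0$ such that, for small $y>0$, the ball $B_{c_0y}(t,\gamma(t)\pm y)$ lies in the above region with $r=2y$. So the mean of $|u-u^\pm(t)|$ on this ball tends to zero with $y$. By Theorem \ref{thm:eps}, so does its essential supremum on the concentric ball of half the radius. Therefore
\[
\esssup_{0<y<\delta}|u(t,\gamma(t)\pm y)-u^\pm(t)|\longrightarrow0\qquad\text{as }\delta\to0,
\]
and dominated convergence completes the proof.
\end{proof}

\end{document}
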